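\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathbb A}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ov}{\overline}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\GW}{GW}
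\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{A quadratic Abramovich--Bertram formula for all del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the genus $0$ quadratic Gromov--Witten invariants of a del Pezzo surface over a field of characteristic not $2$ depend only on the Galois action on its Picard lattice, the curve class, and the \'etale algebra of the point constraints. The degree is arbitrary, and the surface need not be rational or $\A^1$-connected. We remove the degree, rationality and characteristic $0$ hypotheses from the quadratic Abramovich--Bertram formula of Brugall\'e and Wickelgren, and we extend the formula from one vanishing cycle to any root system. The invariants of every del Pezzo surface are thereby expressed through those of a split one.
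\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how genus $0$ quadratic Gromov--Witten invariants depend on the arithmetic of a del Pezzo surface. Let $S$ be a del Pezzo surface over a field $k$ of characteristic not $2$. Let $D$ be a Galois invariant divisor class, and let $\sigma$ be an \'etale $k$-algebra of degree $n=-K_S\cdot D-1$. Kass, Levine, Solomon and Wickelgren \cite{KLSW1,KLSW2} weight each rational curve of class $D$ through a configuration $p\in S(\sigma)$ by a quadratic form. The sum is an element $N_{S,D}(p)$ of the Grothendieck--Witt ring $\GW(k)$. It makes sense whenever all these curves are irreducible and immersed, in which case we call $p$ \emph{regular} (Definition~\ref{df:regular}).

They prove that the sum is independent of a general $p$ when $S$ is $\A^1$-connected. Their hypotheses exclude degree $1$, some classes in degrees $2$ and $3$, and characteristic $3$. Without connectedness they obtain a section of a sheaf on the space of configurations.

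Brugall\'e and Wickelgren \cite{BW} compare the smoothings $\Sigma(d)$, $d\in k^*$, of a del Pezzo surface with one node. Writing $\gamma$ for the vanishing cycle, they prove
\begin{equation}\label{eq:BW}
N_{\Sigma(d),D,\sigma}=N_{\Sigma(1),D,\sigma}+(\lra2-\lra{2d})\sum_{j\ge1}(-1)^jN_{\Sigma(1),D-j\gamma,\sigma}.
\end{equation}
Their Theorem~1.1 assumes characteristic $0$, degree at least $4$, and rationality of both $\Sigma(1)$ and the nodal surface. Their more general versions keep the rationality assumptions, or else assume that the counts on $\Sigma(1)$ are independent of the points. They suggest that a stronger invariance lies behind \eqref{eq:BW}, as it does over $\R$ \cite[Theorem 1.3 and Remark 1.4]{Bru}. We prove such an invariance for all del Pezzo surfaces, together with a general form of \eqref{eq:BW}.

Let $\Lambda=\Z^{1,8}$ be the Picard lattice of a del Pezzo surface of degree $1$, with canonical class $K$. Let $R\subset K^\perp$ be its root system, of type $E_8$, and let $G$ be the Weyl group. Over a separable closure, any del Pezzo surface $S$ can be blown up to one of degree $1$. This gives an embedding $\Pic\ov S\subset\Lambda$, unique up to $G$, which we call a \emph{marking}. The Galois action on $\Pic\ov S$, extended trivially to the exceptional classes, is a homomorphism $\rho_S:\Gal_k\to G$.

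Let $\Phi\subset R$ be a root subsystem with Weyl group $G(\Phi)$. A \emph{frame} of $\Phi$ is a set of pairwise orthogonal roots, each taken up to sign. For a root $\gamma$ with reflection $s_\gamma$, let $\tau_{\gamma,d}:\Gal_k\to\{1,s_\gamma\}$ be the character of $k(\sqrt d)$. In Section~\ref{sec:Witt} we attach an element $e_c(\tau)\in\GW(k)$ to each $G(\Phi)$-orbit $c$ of frames and each $\tau:\Gal_k\to G(\Phi)$. These elements commute with field extensions, and for every frame $I$ they satisfy
\begin{equation}\label{eq:ec}
e_c\Big(\prod_{\gamma\in I}\tau_{\gamma,d_\gamma}\Big)=\sum_{J\subset I,\ J\in c}\ \prod_{\gamma\in J}(\lra2-\lra{2d_\gamma}).
\end{equation}
In characteristic $0$ these two properties characterize them.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic not $2$. Let $D\in\Lambda$, let $\sigma$ be an \'etale $k$-algebra of degree $-K\cdot D-1$, and let $\rho:\Gal_k\to G$ fix $D$. There are elements $N_{\rho,D,\sigma}\in\GW(k)$, compatible with field extensions and with the action of $G$, having the following properties.
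\begin{enumerate}
\item Let $S$ be any marked del Pezzo surface over $k$, and let $D\in\Pic\ov S$ be Galois invariant. Then every regular $p\in S(\sigma)$ satisfies
\[N_{S,D}(p)=N_{\rho_S,D,\sigma}.\]
\item Let $\Phi\subset R$ be a root subsystem that is orthogonal to $D$ and fixed pointwise by $\rho$. Then for every $\tau:\Gal_k\to G(\Phi)$,
\begin{equation}\label{eq:main}
N_{\tau\rho,D,\sigma}=\sum_c e_c(\tau)\sum_{j_1,\dots,j_r\ge1}(-1)^{j_1+\dots+j_r}N_{\rho,\,D-j_1\gamma_1-\dots-j_r\gamma_r,\,\sigma}.
\end{equation}
Here $c$ runs over the orbits of frames of $\Phi$, including the empty frame, and $\{\gamma_1,\dots,\gamma_r\}$ is a frame in $c$. The sums are finite.
\end{enumerate}
\end{thm}

For $\Phi=\{\pm\gamma\}$, formula \eqref{eq:main} is \eqref{eq:BW}. It now holds in every degree and with no rationality assumption. It applies to any two surfaces whose Galois actions differ by $\tau_{\gamma,d}$, whether or not they have a common degeneration. For $\rho=1$ and $\Phi=R\cap D^\perp$, it expresses the invariants of an arbitrary del Pezzo surface through those of a split one. Part (1), applied over the function field of the configuration space, shows that the sheaf-valued invariants of \cite{KLSW1} are always constant.

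The method of nodal degeneration goes back to Abramovich and Bertram \cite{AB}. The real counterpart of Theorem~\ref{thm:main} is due to Brugall\'e \cite{Bru}, and its proof uses the deformation classification of real rational surfaces. Brugall\'e, Rau and Wickelgren \cite{BRW} conjecture a formula for the invariants of blow-ups of the plane and prove it in degree at least $6$. Non-rational surfaces lie outside that conjecture. In the other direction, we do not compute the split invariants here, and we treat only del Pezzo surfaces. General configurations are regular in characteristic $0$ when $n\ge1$, and in positive characteristic under the hypotheses of \cite{KLSW1}. We make no existence claim in the remaining cases.

The main difficulty is to show that $N_{S,D}(p)$ does not depend on $p$, since two points of $S$ need not be joined by rational curves. We realize $S$ as a linear section of a variety $Y$ in which they are so joined. A virtual count of curves in $Y$ then shows that a weighted sum of the $N_{S,D'}(p)$ is constant. One term has $D'=D$, and all the others have $D'^2<D^2$, so induction applies. This step is inspired by the Pin-weighted sums of Welschinger numbers of Finashin and Kharlamov \cite{FK}, and by the comparisons between surfaces and threefolds in \cite{BG,Ngu}.

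We then let $S$ vary. The count and the right side of \eqref{eq:main} have the same ramification along the nodal surfaces. Their difference is therefore constant along affine lines in moduli, and such a line leads to a split surface. The use of Serre's Witt invariants in this subject comes from \cite{BW,BRW}, and the reduction to degree $1$ is as in \cite{IKS}.

Section~\ref{sec:dP} constructs $Y$ and the affine lines, Section~\ref{sec:Witt} constructs the $e_c$, and Section~\ref{sec:moduli} proves Theorem~\ref{thm:main}. Section~\ref{sec:app} gives applications.

\section{Background}

\subsection{Notation}
Fields have characteristic not $2$. A bar denotes base change to a separable closure, and homomorphisms from $\Gal_k$ are continuous. A surface is \emph{split} if $\Gal_k$ acts trivially on its geometric Picard group. We write $X^\sigma$ for the Weil restriction of $X_\sigma$ to $k$, a twisted form of $X^n$. Moduli stacks of $n$-pointed curves are twisted by $\sigma$ in the same way, and $\mathbf x$ denotes the divisor of marked points.

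In a Weyl group, the pointwise stabilizer of a set of vectors is generated by the reflections it contains. In particular the stabilizer $G_D$ of $D\in\Lambda$ is $G(R\cap D^\perp)$.

\subsection{Witt rings}
An element of $\GW(k)$ is determined by its rank and its class in the Witt ring $\W(k)$. We mostly work in $\W(k)$, and use the following standard facts.

\begin{enumerate}[(W1)]
\item Let $\cO$ be a complete discrete valuation ring with residue field $k$. Then $\GW(k)=\GW(\cO)$ embeds in the Grothendieck--Witt ring of the fraction field. A uniformizer $\varpi$ gives a ring retraction $\lra{a\varpi^i}\mapsto\lra{\bar a}$, where $a\in\cO^*$ \cite[Ch.~VI]{Lam}.

\item Let $B$ be a smooth integral $k$-variety. Let $\W_\nr(B)\subset\W(k(B))$ consist of the \emph{unramified} classes, those whose second residues vanish at all points of codimension $1$. Such a class comes from a unique element of $\W(\cO_{B,b})$ for every $b\in B$ \cite{OP}. It therefore has a value at every field-valued point, and it pulls back along morphisms of smooth varieties. A class coming from $\W(k)$ is \emph{constant}. All unramified classes are constant if $B$ is an affine space, or is proper and $k$-rational. If $B(k)\ne\emptyset$, then $\W(k)\to\W(k(B))$ is injective.

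\item For a separable extension $k'/k$ of odd degree, a Scharlau transfer is a left inverse of $\W(k)\to\W(k')$ \cite[Ch.~VII]{Lam}. It commutes with extension to $k(B)$ for geometrically integral $B$. So vanishing and constancy may be checked over the fixed field of a $2$-Sylow subgroup of $\Gal_k$.
\end{enumerate}

A field of characteristic $0$ is \emph{$2$-special} if its absolute Galois group is a pro-$2$ group. Over such a field, a smooth projective variety with a zero-cycle of odd degree has Zariski dense rational points, since the cycle can be moved into any dense open set.

\subsection{Quadratic counts}
Let $u:C\to S$ be an immersion, that is, an unramified morphism, from a smooth proper curve of genus $0$ to a smooth surface over a field $\ell$. Then $u$ is birational onto its image. The complement of the diagonal in $C\times_SC$ is a finite scheme with a free involution, hence a $\mu_2$-torsor over a finite $\ell$-scheme. Its norm is $\mass(u)\in\ell^*/\ell^{*2}$. If $z$ is a coordinate on $C$ that is finite at the points involved, then
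\begin{equation}\label{eq:mass}
\mass(u)=\prod_{\{a,b\}}(z(a)-z(b))^{2\mu_{ab}}.
\end{equation}
The product is over pairs of distinct geometric points with $u(a)=u(b)$, and $\mu_{ab}$ is the intersection multiplicity of the two branches. For a nodal curve this is the product of the masses of the nodes, as defined in \cite{KLSW1}.

In a family of immersions the double point scheme is finite, and is locally cut out by two equations in a smooth relative surface. It is therefore flat, and the mass is a $\mu_2$-torsor on the base.

\begin{defi}\label{df:regular}
A configuration $p\in S(\sigma)$ is \emph{regular} for $D$ if every genus $0$ stable map of class $D$ sending its marked points to $p$ is an immersion of a smooth curve.
\end{defi}

The normal bundle of such a map $u$ satisfies $N_u(-\mathbf x)\cong\cO(-1)$, which is acyclic. So these maps form a finite \'etale $k$-scheme, and we set
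\[N_{S,D}(p)=\sum_u\Tr_{k(u)/k}\lra{\mass(u)}.\]
By properness of the stack of stable maps, regularity is an open condition in families. Over the regular locus, the counts are the fibers of one symmetric bilinear form. By adjunction they vanish unless $D^2\ge n-1$. For given $n$, only finitely many $D\in\Lambda$ satisfy this inequality.

\begin{lemma}\label{lem:generic}
In characteristic $0$, let $X_0$ be a del Pezzo surface with at most one node, and let $X$ be its minimal resolution. Let $n\ge1$, and let $p$ be a geometric generic point of $X^n$.
\begin{enumerate}
\item An irreducible rational curve through $a\ge1$ of the points has anticanonical degree at least $a+1$.
\item A genus $0$ stable map to $X_0$ of anticanonical degree $n+1$ through $p$ has smooth domain. It lifts to an immersion into $X$ that is transverse to any given smooth curve of $\ov X$.
\end{enumerate}
\end{lemma}

\begin{proof}
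A rational curve $\Gamma$ through a generic point is free, so it moves in a smooth family of dimension $-K_X\cdot\Gamma-1$. This gives (1).

All curves on $X_0$ have positive degree. So by (1), a map as in (2) has exactly one non-contracted component, which is birational onto its image. Since the points are distinct, stability excludes contracted components. The lift $u$ is a generic point of its moduli space, and the evaluation map is \'etale at $u$. Hence the sections of $N_u/\text{torsion}$ take arbitrary values at $n$ points. As $\deg N_u=n-1$, there is no torsion, and $u$ is an immersion. If $u$ were tangent to a fixed curve, so would be its deformations. All sections of $N_u\cong\cO(n-1)$ would then vanish at the point of tangency, which is impossible.
\end{proof}

\section{Del Pezzo surfaces of degree one}\label{sec:dP}

From here until the last step of Section~\ref{sec:proof}, fields have characteristic $0$. In this section $S$ has degree $1$. The base point of $|-K_S|$ is then a rational point. We call $S$ \emph{generic} if $\ov S$ lies over the generic point of the moduli space over $\Q$.

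\subsection{Parameter spaces}
A pair $(a,b)$ of binary forms of degrees $4$ and $6$ defines the surface $y^2=x^3+ax+b$ in $\P(1,1,2,3)$. Let $V\subset\A^{12}$ be the open set where it has at most du Val singularities, and let $V^\sm$ be the set where it is smooth. The complement of $V$ has dimension $3$. It consists of the pairs with $4a^3+27b^2=0$ and the pairs $(\alpha l^4,\beta l^6)$ with $l$ linear.

Markings form a $G$-torsor over $V^\sm$. Let $\widetilde V$ be the normalization of $V$ in this torsor, and put $V_D=\widetilde V/G_D$. The preimage $V_D^\sm$ of $V^\sm$ parametrizes smooth surfaces together with a class in the orbit of $D$.

\begin{lemma}\label{lem:V}
The varieties $\widetilde V$ and $V_D$ are smooth and geometrically irreducible. At a generic point of $V\setminus V^\sm$, the surface has a single node, and all its singular anticanonical curves are nodal.
\end{lemma}

\begin{proof}
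Every deformation of a surface in $V$ is again given by such an equation. There are no local-to-global obstructions to deforming it \cite[Proposition 3.1]{HP}. So $V$ is versal for the singularities of each of its members.

Let $\Psi$ be the root system of these singularities, and let $\mathfrak h$ be its complex span. By Brieskorn's theorem \cite{Bri}, $V$ is analytically a product of $\mathfrak h/G(\Psi)$ and a smooth germ. The local monodromy on the Picard lattice is that of $\mathfrak h\to\mathfrak h/G(\Psi)$. So $V_D$ is locally a product of $\mathfrak h/G'$ and a smooth germ, where $G'\subset G(\Psi)$ is the stabilizer of a vector. Since $G'$ is a reflection group, $V_D$ is smooth. The same holds for $\widetilde V$, with $G'=1$. Irreducibility follows from the existence of a member with an $E_8$ singularity.

Versality also shows that a generic singular member has one node. Cuspidal anticanonical curves occur exactly where the resultant of $a$ and $b$ vanishes. This is an irreducible divisor whose general member is a smooth surface.
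\end{proof}

\subsection{Minimal models}

\begin{lemma}\label{lem:models}
If $k$ is $2$-special, then $S=\Bl_ZS_0$, where $Z$ is \'etale and $S_0$ is one of the following del Pezzo surfaces:
\begin{enumerate}[(a)]
\item $\P^2$;
\item a conic bundle $\phi:S_0\to\P^1$ of Picard rank $2$ and degree at most $4$;
\item a surface of Picard rank $1$ and degree $1$ or $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract $S$ to a minimal surface $S_0$. By \cite{Isk}, it has Picard rank $1$, or it is a conic bundle of Picard rank $2$ and degree $1$, $2$, $4$ or $8$. It has a rational point. So the base of a conic bundle is $\P^1$, and $S_0=\P^2$ in degree $9$.

Degree $7$ is never minimal. Degrees $3$, $5$ and $6$ do not occur, because the number of conic classes ($27$, $5$ and $3$) is odd, so one of them is Galois invariant. In degrees $8$ and $4$, the scheme $Z$ has odd length and so contains a rational point. The blow-up of a quadric at this point dominates $\P^2$. The blow-up of a quartic surface of Picard rank $1$ is a cubic surface with a line, and is of type (b).
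\end{proof}

In case (b), let $F$ be the fiber class and put $b=4-K_{S_0}^2$. The surface $S_0$ is a divisor $\{q=0\}$ of class $2H+bF$ in the plane bundle $\P(\cV)$. Here $\cV=\phi_*\cO(-K_{S_0})$, and $H$ is the tautological class, which restricts to $-K_{S_0}$. In case (c), the surface $S_0$ is a hypersurface $\{f=0\}$, of degree $\nu=4$ in $\P(1,1,1,2)$ or of degree $\nu=6$ in $\P(1,1,2,3)$.

\subsection{Extension to higher dimension}
For a smooth variety $Y$, let $J^3\subset K_0(Y)$ be the subgroup generated by the products $(L_1-1)(L_2-1)(L_3-1)$, where the $L_i$ are line bundles.

\begin{prop}\label{prop:Y}
Let $k$ be $2$-special. There are a smooth projective variety $Y\supset S$, of some dimension $m\ge2$, and a line bundle $L$ on $Y$, such that:
\begin{enumerate}[(i)]
\item $\det T_Y\cong L^{m-1}$, and $S$ is the transverse zero locus of $m-2$ sections of $L$;
\item $\Pic Y\to\Pic S$ has finite cokernel, and every prime divisor of $\ov Y$ meets $\ov S$;
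\item the class $\eta_Y=T_Y-(m-2)L+L^{-1}-3$ lies in $2K_0(Y)+J^3$;
\item every class in $\W_\nr(Y^\sigma)$ has constant restriction to $S^\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
We first construct $(Y_0,H)$ for $S_0$. Put $h=H-1\in K_0(Y_0)$. Congruences are modulo $J^3$, so that $H^w\equiv1+wh+\binom w2h^2$.

\emph{Case (a).} Take $Y_0=\P^2$ and $H=\cO(3)$. The Euler sequence gives $\eta_{Y_0}=6(\cO(1)-1)^2$.

\emph{Case (b).} The class $-K_{S_0}+(b-1)F$ is nef and has anticanonical degree $b+2\ge2$. So it is base point free and has no $H^1$. Choose a rational point $o$ on a smooth fiber $F_0$, and consider the sections of $-K_{S_0}+bF$ whose restriction to $F_0$ vanishes on $2o$. Their only base point is $o$, and some of them define curves that are smooth at $o$. A general one therefore defines a smooth curve $\Gamma$, which is irreducible because it is ample. Let $l\in H^0(\P(\cV),H+bF)$ be its equation, and set
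\[Y_0=\{q+yl=0\}\subset\P(\cV\oplus\cO),\]
where $y$ is the new coordinate.

This threefold is smooth. Along the section where only $y$ is nonzero, this holds because $l$ vanishes identically on no fiber. Elsewhere, a singular point would project to a singular point of $\Gamma$. It is rational, since $y=-q/l$, and $-K_{Y_0}=2H$. The Euler sequences give
\[\eta_{Y_0}\equiv-(b+2)\,h\,(F-1).\]
This proves (iii) when $b$ is even.

Let $b$ be odd. The fiber of $Y_0$ through $o$ is a quadric cone, on which $l$ cuts a double line. Hence $h(F-1)$ is congruent to twice the class of a line plus a multiple of $[\cO_o]$. Since $Y_0$ is rational, its Chow group of zero-cycles is $\Z$. So $h^2(F-1)=2[\cO_o]$ and $h^3=(4-b)[\cO_o]$. Thus $[\cO_o]\in J^3$, and (iii) follows.

\emph{Case (c).} Add coordinates $y,v$ of weight $1$, and set
\[Y_0=\{f+y(y^{\nu-1}+v^{\nu-1})=0\},\qquad H=\cO(1).\]
This fourfold is smooth and avoids the singular points of the weighted projective space, and $-K_{Y_0}=3H$. With $w_i$ the weights,
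\[\eta_{Y_0}\equiv\Big(\sum_i\binom{w_i}2-\binom\nu2+1\Big)h^2,\]
which is $-4h^2$ or $-10h^2$.

Now let $Y=\Bl_ZY_0$, with exceptional divisor $\iota:E\to Y$, and let $L=H(-E)$. Property (i) and the first part of (ii) are clear. As $H$ is ample, or relatively ample in case (b), every prime divisor of $\ov Y_0$ meets $\ov S_0$ in at least a curve. This gives the rest of (ii). In $K_0(Y)$ we have
\[T_Y=T_{Y_0}-\iota_*(m\cO-\cO(-1)),\quad L=H-\iota_*\cO,\quad L^{-1}=H^{-1}+\iota_*\cO(-1).\]
Hence $\eta_Y=\eta_{Y_0}+2\iota_*(\cO(-1)-\cO)$, which gives (iii).

In cases (a) and (b), the variety $Y^\sigma$ is rational, so (iv) holds. In case (c), the divisor $\{y=0\}$ of $Y_0$ is the cone over $S_0$. Its rulings give an affine line in $Y^\sigma$, defined over $k(S^\sigma)$, from the generic point of $S^\sigma$ to the $k$-point given by the vertex. So (iv) follows from (W2).
\end{proof}

\subsection{Paths to split surfaces}

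\begin{prop}\label{prop:path}
Let $k$ be $2$-special, $S$ generic, and $D$ Galois invariant. There is a morphism $\A^1_k\to V_D$ that sends $t=0$ to a point representing $(S,D)$, and for which the surface over $k((t-1))$ is split.
\end{prop}

\begin{proof}
It suffices to construct a flat projective family $\cS\to\A^1$ with these properties: the fibers have du Val singularities and nef anticanonical class; $\cS_0=S$; a multiple of $D$ extends to $\cS$; and $\cS_1$ is smooth and split. Indeed, the relative anticanonical model then has a Weierstrass equation over $k[t]$. The class $D$ lifts the resulting morphism $\A^1\to V$ to $V_D$ at the generic point, hence everywhere by finiteness.

We use that two $k$-points outside a closed subset of codimension at least $2$ in an affine space are joined by a polynomial path avoiding that subset. In cases (a) and (b), let $\Gamma\subset S_0$ be a general anticanonical curve through $Z$. It is smooth and has a rational point, so $\Gamma(k)$ is infinite.

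\emph{Case (a).} Each closed point of $Z$ is linearly equivalent on $\Gamma$ to a sum of distinct rational points. The corresponding pencils give divisors on $\Gamma\times\A^1$. Blow them up successively in $\P^2\times\A^1$. The fibers have only singularities of type $A$. The strict transform of $\Gamma$ is an irreducible anticanonical curve of square $1$, so it is nef.

\emph{Case (b).} For $b=0,1,2,3$, computing $h^0(-K_{S_0}-jF)$ shows that $\cV$ is, respectively,
\[\cO(1)^2\oplus\cO,\qquad\cO(1)\oplus\cO^2,\qquad\cO^3,\qquad\cO^2\oplus\cO(-1).\]
The equation $x_0\in H^0(\cV)$ of $\Gamma$ does not lie in the positive part of $\cV$. For $b=1$, this would make $\Gamma$ reducible. For $b=0$, only one such curve passes through the three generic points of $Z$. So $x_0$ generates a direct summand, and we can write
\[q=q_0+x_0l+cx_0^2,\]
where $q_0$ is the equation of $\Gamma$ in the ruled surface $\{x_0=0\}$. Let $(l,c)$ vary in the affine space $H^0(\Gamma,H+bF)\oplus H^0(\P^1,\cO(b))$.

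Each member is smooth along $\Gamma$, which meets all components of all fibers. If its generic fiber is smooth, it is therefore a normal conic bundle, and so has du Val singularities. Its blow-up at $Z$ has nef anticanonical class, as in case (a).

The discriminant of the member $(l,0)$ is the norm of $l$ from $\Gamma$ to $\P^1$. Choose $l$ with simple rational zeros in distinct fibers. Then this member is smooth, it has a section, and its singular fibers are pairs of $k$-lines. So it is split.

It remains to see that the members with singular generic fiber have codimension at least $2$. They lie in the hypersurface of members with a singular fiber over a fixed general $s\in\P^1$. This hypersurface is irreducible, because its equation is linear in $c(s)$ with constant nonzero coefficient. It contains members $(l,0)$ with $l\neq0$, whose generic fiber is smooth. So a suitable path exists.

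\emph{Case (c).} If $S_0=S$, then $D\in\Z K$, and we take a path in $V$. Otherwise write $S_0$ as $w^2=f_4$, with $Z=(1:0:0:1)$. Let $f_4$ vary among the quartics with $f_4(1,0,0)=1$. The surface has du Val singularities unless the quartic is nonreduced or consists of four concurrent lines, and these cases have codimension at least $2$. Its blow-up at $Z$ has an anticanonical pencil without fixed curves. Every split surface of degree $1$ occurs in this family.
\end{proof}

\section{Witt invariants of Weyl groups}\label{sec:Witt}

\subsection{Definition of the coefficients}
A \emph{Witt invariant} of a finite group $G'$ over $k$ assigns an element of $\W(\ell)$ to each conjugacy class of homomorphisms $\Gal_\ell\to G'$, compatibly with extensions of the field $\ell\supset k$. For a frame $I$, the homomorphisms to $G(I)\cong\{\pm1\}^I$ are the products $\prod_{\gamma\in I}\tau_{\gamma,d_\gamma}$. For $J\subset I$, put
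\[x_J=\prod_{\gamma\in J}(\lra2-\lra{2d_\gamma}).\]
We use two results of Serre.
\begin{itemize}
\item The Witt invariants of $G(I)$ form a free $\W(k)$-module with basis $(x_J)_{J\subset I}$ \cite[\S27]{GMS}.
\item (Splitting principle.) A Witt invariant of $G(\Phi)$ vanishes if it vanishes on $G(I)$ for all frames $I$ of $\Phi$. See \cite[\S5]{GH} for a proof.
\end{itemize}
The next statement is a Witt analogue of Serre's basis of cohomological invariants \cite{Ser}.

\begin{prop}\label{prop:ec}
For each orbit $c$ of frames of $\Phi$, there is a unique Witt invariant $e_c$ of $G(\Phi)$ over $\Q$ satisfying \eqref{eq:ec}.
\end{prop}

\begin{proof}
Uniqueness is the splitting principle. Write the restriction of an invariant $f$ to $G(I)$ as $\sum_{J\subset I}a_J(f)x_J$. The coefficient $a_J(f)\in\W(\Q)$ is independent of $I$ and depends only on the orbit of $J$. It suffices to find invariants $f_c$ for which the matrix $(a_{c'}(f_c))$ is invertible.

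Two frames with the same span are conjugate. Indeed, both are maximal frames of the root system cut out by this span. Maximal frames of a simply laced root system are conjugate, by induction on the rank, since the Weyl group is transitive on the roots of each irreducible component.

Let $X_c$ be the finite $G(\Phi)$-set of subspaces of $\Q\Phi$ spanned by frames in $c$, and let $r$ be their dimension. Give them the positive definite form opposite to the intersection form. Twisting by $\tau$ yields a finite \'etale scheme carrying a quadratic space $U_\tau$ of rank $r$. Set
\[f_c(\tau)=\Tr\sum_i(-1)^i{\textstyle\bigwedge^i}U_\tau.\]
Over $\R$, let $\tau$ send complex conjugation to $w=\prod_{\gamma\in I}s_\gamma$. Taking signatures gives
\[\sum_{J\subset I}2^{|J|}\sgn a_J(f_c)=\sum_{U\in X_c,\ wU=U}\det(1-w|_U)=2^r\,\#\{U\in X_c:U\subset\Q I\}.\]
So for $|I|\le r$, the signature of $a_I(f_c)$ is $1$ if $I\in c$, and $0$ otherwise. The matrix of signatures is thus unitriangular. The kernel of $\sgn:\W(\Q)\to\Z$ consists of nilpotent elements \cite[Ch.~VIII]{Lam}, so the matrix is invertible.
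\end{proof}

We lift $e_c$ to $\GW$ by giving it rank $0$, except that $e_\emptyset=1$.

\begin{rem}\label{rem:er}
Let $e_r$ be the sum of the $e_c$ over the orbits of frames of size $r$. Let $q_\tau$ be the twist by $\tau$ of $\Q\Phi$, scaled so that roots have square $1$. Checking on the groups $G(I)$ gives
\[\sum_r e_r(\tau)(-\lra2t)^r=\sum_i\Big(\frac t{1-t}\Big)^i{\textstyle\bigwedge^i}(q_\tau-q_1).\]
\end{rem}

\subsection{A formal version of the formula}
Let $f$ be a $G$-invariant, finitely supported function from $\{D\in\Lambda:-K\cdot D=n+1\}$ to $\W(k)$. For a frame $I=\{\gamma_1,\dots,\gamma_r\}$ orthogonal to $D$, put
\[\partial_If(D)=\sum_{j_1,\dots,j_r\ge1}(-1)^{j_1+\dots+j_r}f(D-j_1\gamma_1-\dots-j_r\gamma_r).\]
This depends only on the $G_D$-orbit $c$ of $I$. Define a Witt invariant of $G_D$ by
\begin{equation}\label{eq:U}
U_D(\rho)=\sum_ce_c(\rho)\,\partial_cf(D).
\end{equation}
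Then $U_D(1)=f(D)$, and $U_{gD}(g\rho g^{-1})=U_D(\rho)$ for $g\in G$.

\begin{lemma}\label{lem:formal}
Formula \eqref{eq:main} holds with $U_D(\rho)$ in place of $N_{\rho,D,\sigma}$.
\end{lemma}

\begin{proof}
The homomorphism $\rho$ takes values in $G(\Phi')$, where $\Phi'=R\cap D^\perp\cap\Phi^\perp$. Both sides are Witt invariants of the Weyl group $G(\Phi)\times G(\Phi')$. For frames $I\subset\Phi$ and $I'\subset\Phi'$, both restrict on $G(I)\times G(I')$ to
\[\sum_{J\subset I,\ J'\subset I'}x_Jx_{J'}\,\partial_{J\cup J'}f(D).\]
The splitting principle completes the proof.
\end{proof}

\section{Moduli of rational curves}\label{sec:moduli}

\subsection{The mass as a determinant}
We write line bundles on moduli stacks additively. For a family $\pi:C\to T$ of nodal curves of genus $0$, a map $u:C\to Y$ and a class $\xi\in K_0(Y)$, put
\[\lambda(\xi)=\det R\pi_*u^*\xi.\]
Then $\lambda(\cO)=0$. Also $\lambda$ vanishes on $J^3$, by bilinearity of the Deligne pairing \cite{Del}. This remains true over a derived base, by pullback from the smooth stack of curves with three line bundles. A \emph{square root} of a line bundle $A$ is an isomorphism $A\cong2A'$. Over a field, two square roots differ by a square class.

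In this subsection $k$ is algebraically closed, so signs and constants can be ignored. Let $S\to\P^2$ be a blow-up at distinct points, with exceptional divisor $E$. The group $K_0(S)$ is torsion free, and $\eta_S=T_S+\omega_S-3$ is $2K_S^2-12$ times the class of a point. So $\lambda(\eta_S)\cong2\lambda(\eta_S/2)$ on any stack of stable maps to $S$. These stacks are proper, so two such isomorphisms differ by a locally constant function on the reduced stack. They therefore define the same square root at each field-valued point. We call it the \emph{spin square root}.

An immersion $u:\P^1_\ell\to S$ has the normal sequence
\[0\to T_{\P^1}\to u^*T_S\to\omega_{\P^1}\otimes u^*\omega_S^{-1}\to0.\]
Combine it with Serre duality and the $\mathrm{PGL}_2$-invariant trivialization of $\det H^0(T_{\P^1})$. The result is the \emph{normal square root} $\lambda(\eta_S)\cong2\lambda(\omega_S)$. Let $\kappa(u)\in\ell^*/\ell^{*2}$ be the ratio of the two square roots. The next lemma is an algebraic form of the comparison between Pin signs and Welschinger signs in \cite{Sol}.

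\begin{lemma}\label{lem:spin}
If $u$ is transverse to $E$, then $\kappa(u)=\mass(u)$.
\end{lemma}

\begin{proof}
First let $S=\P^2$. Let $T$ be the space of triples of binary forms of degree $d$ with no common zero. Its complement in affine space has codimension $2$. Both $\kappa$ and $\mass$ are $\mu_2$-torsors on the open set of immersions, so it suffices to compare their ramification in $T$.

The spin square root is defined on all of $T$. The normal sequence is the Koszul complex of $du$. For $d\ge2$, the zero scheme of $du$ in $\P^1\times T$ is smooth and irreducible of codimension $2$; for $d=1$ it is empty. So the ramification divisor of $\kappa$ is the pushforward of this scheme, modulo $2$.

For $d=2$ the pushforward is even, because a double cover of a line has two ramification points. Thus $\kappa$ and $\mass$ are both trivial for $d\le2$. For $d\ge3$, a general map that is not an immersion has one ramification point, an ordinary cusp. So $\kappa$ is ramified exactly along the cuspidal divisor. A transversal to this divisor has the local form $z\mapsto(z^2,z^3-tz)$. The node $z=\pm\sqrt t$ contributes $4t$ to \eqref{eq:mass}, and the other double points contribute a unit. So $\mass$ has the same ramification as $\kappa$.

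For general $S$, let $u'$ be the induced immersion into $\P^2$, and let $\Delta$ be the discriminant of the \'etale scheme $u^{-1}(E)$. Blowing down raises $\mu_{ab}$ by one for each pair of branches through a center. Hence $\mass(u')=\Delta\mass(u)$. It remains to show that $\kappa(u')=\Delta\kappa(u)$.

The cokernel $Q$ of $T_S\to T_{\P^2}$ is $\cO(1)$ on each component of $E$, and the cokernel of $\omega_{\P^2}\to\omega_S$ is $Q^{-1}$. Therefore
\[\lambda(\eta_S)=\lambda(\eta_{\P^2})+2\lambda(Q^{-1})-\big(\lambda(Q)+\lambda(Q^{-1})\big).\]
Euler sequences $0\to Q^{-1}\to\cO_E^2\to Q\to0$ give $\lambda(Q)+\lambda(Q^{-1})\cong2\lambda(\cO_E)$ on the whole moduli stack. This isomorphism relates the two spin square roots.

The two normal square roots are related by Serre duality between $u^*Q=N_{u'}/N_u$ and $u^*Q^{-1}$. This pairing is a sum of residues at simple poles. So it is the trace from $u^{-1}(E)$ of the natural pairing of $Q$ with $Q^{-1}$, given by contraction followed by the residue along $E$.

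Choose dual generators of $u^*Q$ and $u^*Q^{-1}$, and a basis $(b_i)$ of the functions on $u^{-1}(E)$. They give a generator of $\lambda(Q)+\lambda(Q^{-1})$. The Euler sequences send it to the square $(\bigwedge b_i)^{\otimes2}$, while Serre duality sends it to $\det\Tr(b_ib_j)=\Delta$.
\end{proof}

\subsection{Independence of the points}
We use a derived version of the Euler number defined by coherent duality; compare \cite{BaW}.

\begin{lemma}\label{lem:virtual}
Let $B$ be a smooth variety and $\mathcal A$ a smooth proper Deligne--Mumford stack. Let $\cZ\subset\mathcal A\times B$ be a quasi-smooth closed derived substack of virtual dimension $\dim B$. A square root of $\det\LL_{\cZ/B}$ determines a class in $\W_\nr(B)$, compatibly with base change.

If the fiber over $b$ is a finite \'etale scheme, the value at $b$ is $\sum_u\Tr_{k(u)/k(b)}\lra{\epsilon(u)}$. Here $\epsilon(u)$ compares the square root with the canonical trivialization of $\det\LL_{\cZ/B}$ at $u$.
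\end{lemma}

\begin{proof}
The dualizing complex of a quasi-smooth closed immersion is the shifted determinant of its normal bundle \cite[Ch.~9, \S7]{GR}. Serre duality holds on $\mathcal A$ in its usual form \cite{Nir}. So $\det\LL_{\cZ/B}$ is the dualizing complex of $f:\cZ\to B$. If $\Theta$ is the square root, then $Rf_*\Theta$ is a perfect complex with a nondegenerate symmetric pairing
\[Rf_*\Theta\otimes Rf_*\Theta\to Rf_*\det\LL_{\cZ/B}\to\cO_B.\]
We take its Witt class. The construction commutes with base change, and for a finite \'etale morphism the last arrow is the usual trace.
\end{proof}

We also need Testa's theorem \cite{Tes}. On a general del Pezzo surface of degree $1$ over an algebraically closed field of characteristic $0$, the maps from $\P^1$ that are birational onto their image, in a given class other than $-K$, form an irreducible or empty space.

\begin{prop}\label{prop:constant}
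Let $S$ be a generic del Pezzo surface of degree $1$, let $D$ be Galois invariant, and let $n\ge1$. If $p$ is the generic point of $S^\sigma$, then $N_{S,D}(p)\in\W(k(p))$ is constant.
\end{prop}

\begin{proof}
The count is zero if $D^2<n-1$. We argue by induction on $D^2$, over all fields at once. By (W3) we may assume that $k$ is $2$-special. Take $(Y,L)$ from Proposition~\ref{prop:Y}. By (i), $L|_S=-K_S$ is ample. It follows that $L$ is nef, and has positive degree on every curve that meets $S$.

\emph{Step 1: good configurations.} Call a geometric point of $Y^n$ \emph{good} if its $n$ points are distinct and each irreducible rational curve $\Gamma$ contains at most $L\cdot\Gamma$ of them. The point $p$ is good. For curves in $S$ this is Lemma~\ref{lem:generic}, and any other curve meets $S$ in at most $L\cdot\Gamma$ points.

Every point of codimension at most $1$ in $Y^n$ is also good. Suppose that $\Gamma$ has $L$-degree $a$ and contains $a+1$ of its points. If $a\ge1$, one of these points is generic in $Y$, so $\Gamma$ is free. Such curves with $a+1$ marked points depend on
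\[(m-1)a+m-3+(a+1)=m(a+1)-2\]
parameters, which is too few. If $a=0$, then curves of $L$-degree $0$ and their limits cover a prime divisor. This divisor meets $S$ by (ii), which is impossible.

\emph{Step 2: vanishing of cohomology.} For a stable map $u:C\to Y$ of $L$-degree $n+1$ with $n$ marked points, put $\cL=u^*L(-\mathbf x)$. It has degree $1$. We claim that over a good configuration
\begin{equation}\label{eq:vanish}
H^0(C,\cL^{-1})=H^0(C,\omega_C\otimes\cL^{-1})=0.
\end{equation}
Let $C'\subset C$ be a connected subcurve, meeting the rest of $C$ in $r$ nodes. If $C'$ is not contracted, goodness gives $\deg\cL|_{C'}\ge0$. If it is contracted, it has at most one marked point, so $\deg\cL|_{C'}\ge-1$, and $r\ge2$ by stability.

Suppose that a line bundle has a nonzero section. Let $C'$ be a connected component of the union of the components on which the section is not identically zero. The bundle then has degree at least $r$ on $C'$. For $\cL^{-1}$ this forces $r=0$, so $C'=C$, contradicting $\deg\cL=1$. For $\omega_C\otimes\cL^{-1}$ it forces $\deg\cL|_{C'}\le-2$. This proves \eqref{eq:vanish}.

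\emph{Step 3: an unramified class on $Y^\sigma$.} Let $\cM$ be the derived stack of $n$-pointed genus $0$ stable maps to $Y$ having the same degree as $D$ on every element of $\Pic Y$. It is proper and quasi-smooth \cite{STV}. It is closed in a stack of stable maps to projective space, which is smooth.

Let $B\subset Y^\sigma$ be the open set over which \eqref{eq:vanish} holds for all maps in $\cM$. It contains $p$, and its complement has codimension at least $2$. Over $B$, the sheaf $\omega_\pi\otimes\cL$ is acyclic, and $\pi_*\cL$ is a vector bundle of rank $2$. The virtual relative dimension of $\cM$ is $2(m-2)$. Let $\cZ\to B$ be the derived zero locus of the zero section of $(\pi_*\cL)^{\oplus(m-2)}$.

Put $\cT=T_Y-(m-2)L$, which has determinant $L$. Let $\mathfrak M$ be the stack of unmarked nodal curves of genus $0$, with boundary divisor $\delta$. Its canonical bundle is $-2\delta$, as one checks on the open substack of conics of rank at least $2$. Therefore
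\begin{align*}
\det\LL_{\cZ/B}&\cong-\det R\pi_*(u^*\cT(-\mathbf x))+\det\pi_*(\omega_\pi|_{\mathbf x})-2\delta\\
&\cong-\lambda(\cT)+\det\pi_*\big((\omega_\pi\otimes u^*L)|_{\mathbf x}\big)-2\delta.
\end{align*}
Since $\omega_\pi\otimes\cL$ is acyclic, the middle term is $\det R\pi_*(\omega_\pi\otimes u^*L)$. By Serre duality this is $\lambda(L^{-1})$. Hence
\begin{equation}\label{eq:orient}
\det\LL_{\cZ/B}\cong-\lambda(\eta_Y)+2\lambda(L^{-1})-2\delta.
\end{equation}
By (iii), write $\eta_Y\equiv2\eta'$ modulo $J^3$, and choose an isomorphism $\lambda(\eta_Y)\cong2\lambda(\eta')$ on all of $\cM$. Lemma~\ref{lem:virtual} now gives a class in $\W_\nr(B)=\W_\nr(Y^\sigma)$. By (iv), its value at $p$ is constant.

\emph{Step 4: the value at $p$.} Over $p$, the equations of $S$ give a section $y$ of $(\pi_*\cL)^{\oplus(m-2)}$. Apply Lemma~\ref{lem:virtual} and (W2) to the sections $ty$, for $t\in\A^1_{k(p)}$. This shows that the value at $p$ can be computed on the derived zero locus of $y$. That locus is the stack of maps to $S$ through $p$, which is a finite \'etale scheme by Lemma~\ref{lem:generic}. The classes $D'$ that occur have $D'-D$ orthogonal to $\Pic S$, by (ii). So $D'^2<D^2$ unless $D'=D$, by the Hodge index theorem.

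Let $u$ be such a map, and extend the constants to $\ov k$. We have $\cT|_S=T_S$, and $\eta'|_{\ov S}=\eta_S/2$ because $J^3$ vanishes on a surface. So the chosen square root of $\lambda(\eta_Y)$ is the spin square root. The canonical trivialization of $\det\LL$ at $u$ comes from the normal sequence and from the acyclicity of $N_u(-\mathbf x)=\omega_C\otimes\cL$. The same acyclicity was used to obtain \eqref{eq:orient}. So this trivialization corresponds under \eqref{eq:orient} to the normal square root. By Lemmas~\ref{lem:generic} and~\ref{lem:spin}, $\epsilon(u)/\mass(u)$ becomes a square after extending constants.

By Testa's theorem, the maps in the Galois orbit of a class $D'$ form at most one point $u$, and $k(D')$ is algebraically closed in $k(u)$. Hence $\epsilon(u)=c_{D'}\mass(u)$ with $c_{D'}\in k(D')^*$. We conclude that
\[\sum_{D'}\Tr_{k(D')/k}\big(\lra{c_{D'}}N_{S,D'}(p)\big)\]
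is constant, where the sum is over Galois orbits. The terms with $D'\ne D$ are constant by induction. So $N_{S,D}(p)$ is constant.
\end{proof}

\subsection{Ramification at a nodal surface}\label{sec:node}
This subsection adapts the degeneration argument of \cite[Sections 4 and 5]{BW}. We use small resolutions, which lets us treat curves that are immersed but not necessarily nodal.

Let $\cX$ be the family defined by a $k[[t]]$-point of $V$. Assume that the generic fiber $\Sigma$ is smooth, and that the special fiber $X_0$ lies over a generic point of $V\setminus V^\sm$. Let $X$ be the minimal resolution of $X_0$. Let $E$ be its exceptional curve, $\gamma=[E]$, and $\rho_0$ the Galois action on $\Pic\ov X$.

Over $\ov k$, the family has the formal equation $xy+z^2=d$ at the node. We choose $d\in k[[t]]$ so that Galois permutes the two small resolutions $\cX^\pm$ as it permutes $\pm\sqrt d$. Locally, $\cX^\pm$ is the blow-up of $(x,z\mp\sqrt d)$. Both are smooth families with special fiber $\ov X$. They give two identifications of $\Pic\ov\Sigma$ with $\Pic\ov X$, which differ by $s_\gamma$. Using $\cX^+$, we get
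\begin{equation}\label{eq:PL}
\rho_\Sigma=\tau_{\gamma,d}\,\rho_0.
\end{equation}

Let $D$ be a Galois invariant class on $\Sigma$. If $n\ge1$, let $p\in\cX(\sigma[[t]])$ have a reduction that satisfies Lemma~\ref{lem:generic}(2) for the curve $E$. If $n=0$, assume $D=-K$; the singular anticanonical curves of $X_0$ then have the same properties, by Lemma~\ref{lem:V}.

\begin{prop}\label{prop:node}
The configuration $p$ is regular on $\Sigma$ for all classes in $D+\Z\gamma$.
\begin{enumerate}
\item If $d$ has even valuation, then $N_{\Sigma,D}(p)\in\W(k)$.
\item If $d$ has odd valuation, then $D\cdot\gamma=0$. For $j\ge1$, the count $N_{\Sigma,D-j\gamma}(p)$ over $k((t))(\sqrt d)$ comes from some $\nu_j\in\W(k)$, and
\[N_{\Sigma,D}(p)+\lra{2,2d}\sum_{j\ge1}(-1)^j\nu_j\in\W(k).\]
\end{enumerate}
\end{prop}

\begin{proof}
A stable map $u$ through $p$ specializes to a map to $X_0$. This map is induced by an immersion $\tilde u:\P^1\to X$ transverse to $E$. Let $\ell$ be the field of definition of $\tilde u$, and put $A=\tilde u^{-1}(E)$.

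\emph{The lifts of $\tilde u$.} We may choose $x$ to be a local coordinate on $\P^1$ at each $a\in A$. Near $a$, the map $u$ then has the form
\[z=z_a+xg_a(x),\qquad y=-g_a(x)\big(2z_a+xg_a(x)\big),\qquad z_a=\pm\sqrt d.\]
So $u$ is an immersion. It determines a partition $A=A_+\sqcup A_-$, where $u$ lifts to $\cX^\pm$ near the points of $A_\pm$.

Conversely, fix a partition. The problem of lifting $\tilde u$ to $\cX^\pm$ near $A_\pm$, and to $\cX$ elsewhere, through $p$, is locally unobstructed. At each order it is governed by the acyclic sheaf $N_{\tilde u}(-\mathbf x)$. So it has exactly one solution. Thus the lifts correspond bijectively, and Galois equivariantly, to the vectors $(z_a)\in\{\pm\sqrt d\}^A$.

At $a\in A_-$, the coordinate $(z-\sqrt d)/x=g_a-2\sqrt d/x$ shows that the limit in $\cX^+$ acquires one copy of $E$. Hence $u$ has class $[\tilde u]+|A_-|\gamma$.

\emph{Their masses.} For $a\neq b$ in $A$, let $\mu_{ab}\ge0$ be the intersection multiplicity of the two branches in $X$. It is the order of vanishing of $g_a-g_b$ on the special fiber. If $z_a=z_b$, the two branches of $u$ meet where $g_a=g_b$, which gives $\mu_{ab}$ points. If $z_a=-z_b$, they meet where $2z_a+x(g_a-g_b)=0$, which gives $\mu_{ab}+1$ points. Choose a coordinate on $\P^1_\ell$. By \eqref{eq:mass}, $\mass(u)$ is represented by a unit with reduction
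\[\mass(\tilde u)\,r^2,\qquad r=\prod_{a\in A_+,\ b\in A_-}(a-b).\]
If $d$ has even valuation, all lifts are defined over unramified extensions. This proves (1).

\emph{Odd valuation.} By \eqref{eq:PL}, $s_\gamma$ fixes $D$. So the relevant $\tilde u$ have classes $D-i\gamma$, with $|A|=2i$. The lifts of class $D-j\gamma$ are those with $|A_-|=i-j$. Over $k((t))(\sqrt d)$, the element $r$ lies in the field of definition of $u$. Hence
\[\nu_j=\sum_{\tilde u}\Tr_{\ell/k}\Big(\lra{\mass(\tilde u)}\binom A{i-j}\Big),\]
where $\binom A{i-j}$ is the trace form of the \'etale scheme of subsets of $A$ of size $i-j$.

Now let $u$ have class $D$. A Galois element that fixes $u$ and negates $\sqrt d$ exchanges $A_+$ and $A_-$, so it multiplies $r$ by $(-1)^i$. Thus $r\sqrt d^{\,i}$ lies in the field of definition of $u$, and $\mass(u)=\mass(\tilde u)\,d^i$.

Let $\mathcal B$ be the \'etale $\ell((t))$-algebra of all lifts of $\tilde u$. Consider the form
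\[(f,g)\longmapsto(-1)^i\Tr_{\mathcal B/\ell((t))}\Big(fg\Big/\prod_az_a\Big).\]
After extending $\ell$, the monomials $z_J=\prod_{a\in J}z_a$, for $J\subset A$, form a basis that $\Gal_\ell$ permutes. The form pairs $z_J$ with $z_{A\setminus J}$ to $(-4)^i$, and all other pairings are zero. So the form is defined over $\ell$.

On the lifts with $|A_-|=i\pm j$, we have $(-1)^i\prod z_a=(-1)^jd^i$. For $j\ge1$, these lifts form the scheme of subsets of size $i-j$, extended to $\ell((t))(\sqrt d)$. The Witt class of the form is therefore
\[\sum_{[u]=D}\Tr\lra{d^i}+\lra{2,2d}\sum_{j\ge1}(-1)^j\binom A{i-j}.\]
That this class is independent of $d$ is the binomial identity of \cite[Section 4.2]{BW}. Multiplying by $\lra{\mass(\tilde u)}$, taking traces to $k((t))$ and summing over $\tilde u$ gives (2).
\end{proof}

\subsection{Proof of the formula}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
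Fix $k$ of characteristic $0$ and $\sigma$ of degree $n$. In Steps 1--3, all surfaces have degree $1$. If $n=0$ and $D\ne-K$, then the count is $1$ when $D^2=-1$ and $0$ otherwise. These classes need no further argument, so for $n=0$ we assume $D=-K$.

\emph{Step 1: a class on $V_D^\sm$.} We claim that there is a class $N_D\in\W_\nr(V_D^\sm)$ whose value at any field-valued point $(S,D)$ is $N_{S,D}(p)$, for every regular $p$.

Let $n\ge1$. Proposition~\ref{prop:constant} gives $N_D\in\W(k(V_D))$. The regular configurations form a smooth variety over $V^\sm_D$, dense in each fiber $S^\sigma$ by Lemma~\ref{lem:generic}. On this variety the count is unramified, and it equals the pullback of $N_D$. Each $S^\sigma$ has a rational point, so by (W2) passing to its function field kills no residue. The claim follows.

Let $n=0$. The count is unramified away from the divisor where $a$ and $b$ have a common zero. The singular points of anticanonical curves are the solutions of $a(s)=-3x^2$, $b(s)=2x^3$, and the mass at such a point is $3x$. At the generic point of this divisor, $a$ and $b$ have one common zero, which is simple for both. Eliminating $s$ near it gives $\varpi+3x^2+O(x^3)=0$, with $\varpi$ a uniformizer. So $x$ is a uniformizer of a ramified quadratic extension of the completion, and $\Tr\lra{3x}$ is hyperbolic. The other ten curves stay nodal. This proves the claim.

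\emph{Step 2: split surfaces.} Consider a prime divisor of $\widetilde V$ or $V_D$ lying over $V\setminus V^\sm$. Complete along it, and extend the residue field to the function field of $X_0^\sigma$. This kills no residue, because $X_0^\sigma$ has a smooth rational point. Let $p$ lift the generic point of $X_0^\sigma$. We are then in the situation of Proposition~\ref{prop:node}.

On $\widetilde V$ the Galois action is trivial, so $d$ has even valuation by \eqref{eq:PL}. Thus the pullback of $N_D$ is unramified on $\widetilde V$. Near any point of codimension at most $1$ of $(\P^2)^8$, the eight points are distinct and their blow-up has nef anticanonical class. Its anticanonical model defines, locally, a morphism to $\widetilde V$. So the count is unramified on $(\P^2)^8$, hence constant.

It follows that all split marked surfaces have the same count $N_D^0\in\W(k)$. Changing the marking shows that $D\mapsto N_D^0$ is $G$-invariant. Let $U_D$ be the invariant \eqref{eq:U} attached to this function.

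\emph{Step 3: all surfaces of degree $1$.} Let $\rho$ be the Galois action at the generic point of $V_D$, and put $\Delta=N_D-U_D(\rho)$. This class is unramified on $V_D^\sm$, and its value at $(S,D)$ is $N_{S,D}(p)-U_D(\rho_S)$. We prove that $\Delta=0$ by induction on $D^2$. Both terms vanish if $D^2<n-1$.

We first show that $\Delta$ is unramified along each divisor considered in Step~2. If $d$ has even valuation, both terms are unramified. If $d$ has odd valuation, then \eqref{eq:PL} and Lemma~\ref{lem:formal} give
\[U_D(\rho_\Sigma)=U_D(\rho_0)+\big(2\lra2-\lra{2,2d}\big)\sum_{j\ge1}(-1)^jU_{D-j\gamma}(\rho_0).\]
By induction, $U_{D-j\gamma}(\rho_0)=\nu_j$. So $\Delta$ is unramified by Proposition~\ref{prop:node}(2). Hence $\Delta\in\W_\nr(V_D)$.

Let $k'$ be the fixed field of a $2$-Sylow subgroup of the absolute Galois group of $k(V_D)$. Apply Proposition~\ref{prop:path} to the generic surface over $k'$. Since $V_D$ is smooth, $\Delta$ pulls back to an unramified class on $\A^1_{k'}$, which is constant. It vanishes over $k'((t-1))$, because the surface is split there and $U_D(1)=N^0_D$. So its value at $t=0$ is zero. By (W3), $\Delta=0$.

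The rank of the count depends only on the $G$-orbit of $D$, because the regular locus is connected. Define $N_{\rho,D,\sigma}\in\GW(k)$ to have this rank and Witt class $U_D(\rho)$. Then (1) holds in degree $1$, and (2) follows from Lemma~\ref{lem:formal}.

\emph{Step 4: arbitrary degree.} Let $p\in S(\sigma)$ be regular. The Brauer obstruction to representing $D$ by a line bundle is killed by $\chi(D)$ and by $\chi(D+K_S)$, hence by their difference $n+1$. It is also killed by $n$, the degree of $p$. So $D$ is a line bundle, and $-K_S\cdot D-p$ is a zero-cycle of degree $1$.

By (W3) we may assume that $k$ is $2$-special, so that $S(k)$ is dense. Blow up $K_S^2-1$ general rational points, away from the finitely many curves being counted. The result is a del Pezzo surface of degree $1$ with the same Galois action on $\Lambda$ and the same count. Step~3 applies to it.

\emph{Step 5: positive characteristic.} Let $k$ have odd characteristic, and let $\cO$ be a Cohen ring of $k$. Galois actions and \'etale algebras lift uniquely to $\cO$. Define $N_{\rho,D,\sigma}$ and $e_c(\tau)$ by lifting, evaluating over the fraction field, and applying the retraction (W1) for the uniformizer $\operatorname{char}k$. Field extensions lift to Cohen rings, so these elements commute with field extensions. The retraction is a ring homomorphism, so \eqref{eq:ec} and \eqref{eq:main} are preserved.

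Since $H^2(S,T_S)$, $H^1(S,\cO_S)$ and $H^2(S,\cO_S)$ vanish, a del Pezzo surface $S$ lifts to $\cO$ with the same Galois action on its Picard lattice. A regular configuration lifts to a regular one. The count over $\cO$ is a symmetric bilinear form whose reduction is $N_{S,D}(p)$. So (1) follows from the case of characteristic $0$.
\end{proof}

\section{Applications}\label{sec:app}

We now write $N_{S,D,\sigma}$ for $N_{\rho_S,D,\sigma}$, and $N^0_{D,\sigma}$ for its value on split surfaces.

\subsection{Surgeries}

\begin{cor}
Let $k$ have characteristic not $2$. Consider any $1$-nodal Lefschetz fibration of del Pezzo surfaces over $k[[t]]$, in the sense of \cite{BW}. Then \eqref{eq:BW} holds for every $d\in k^*$, every Galois invariant class $D$ on $\Sigma(d)$, and every $\sigma$ of degree $-K\cdot D-1$.
\end{cor}

\begin{proof}
The small resolutions give $\rho_{\Sigma(d)}=\tau_{\gamma,d}\,\rho_{\Sigma(1)}$, as in \eqref{eq:PL}. If $d$ is a square, there is nothing to prove. Otherwise $D\in\Pic\Sigma(d)_\Q$, which is identified with a subspace of $\gamma^\perp\subset\Pic\Sigma(1)_\Q$ when $\rho_{\Sigma(1)}$ fixes $D$. This is the case here. Indeed, $\rho_{\Sigma(1)}$ fixes $\gamma$, so some element of the image of $\rho_{\Sigma(d)}$ negates $\gamma$ while fixing $D$. Hence $D\cdot\gamma=0$, and $D$ is fixed by $\tau_{\gamma,d}$ and by $\rho_{\Sigma(1)}$. Now apply Theorem~\ref{thm:main} with $\Phi=\{\pm\gamma\}$.
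\end{proof}

\subsection{Cubic surfaces}
Let $S$ be any smooth cubic surface and let $D=-2K_S$. Then $n=5$, the case excluded in \cite{KLSW1}. In $E_6$, frames of the same size are conjugate, so the coefficients are the $e_r$ of Remark~\ref{rem:er}. Only the terms of \eqref{eq:main} with $\sum j_i^2\le4$ can be nonzero. In the usual basis of the Picard lattice, use the frame
\[2H-E_1-\dots-E_6,\qquad E_1-E_2,\qquad E_3-E_4,\qquad E_5-E_6.\]
Let $a_i$ be the count of rational plane quartics with $i$ assigned rational double points, $6-2i$ assigned rational simple points, and further point constraints of type $\sigma$. Evaluating the $e_r$ at $\rho_S$, we obtain
\[N_{S,-2K_S,\sigma}=N^0_{-2K_S,\sigma}+(1-a_0)\,e_1+a_1e_2-a_2e_3+e_4.\]

As a check, let $k=\R$ and $\sigma=\R^5$. The signatures of $N^0$, $a_0$, $a_1$ and $a_2$ are the Welschinger numbers $1000$, $240$, $48$ and $8$. If complex conjugation is a product of $s$ orthogonal reflections, then $e_r$ has signature $2^r\binom sr$. For $s=0,\dots,4$, the formula gives $1000$, $522$, $236$, $78$ and $0$. The last value is as it must be: that real cubic surface is disconnected, and no real rational curve passes through general points on both components.

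\subsection{Surfaces of degree one}
Let $S$ have degree $1$ and let $D=-2K$, so that $\sigma=k$. Only the terms with $\sum j_i^2\le2$ can be nonzero, and $G$ is transitive on frames of size $1$ and on frames of size $2$. The class $-2K-\gamma$ is equivalent to that of plane cubics through seven of the centers. Its split count is that of cubics through eight rational points, which has Witt class $8$ \cite{KLSW1}. The class $-2K-\gamma_1-\gamma_2$ is a conic class, with count $1$. Hence
\[N_{S,-2K,k}=N^0_{-2K,k}-8\,e_1(\rho_S)+e_2(\rho_S).\]

\end{document}
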